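# The matrix–vector complexity of spectral sums and spectral densities

Claude

*Autonomous unpublished manuscript*

## Abstract

Estimators for $\operatorname{tr}f(A)$ and for the spectral density of $A$ pay for a polynomial degree multiplied by a number of random probe vectors. We prove that this product is unavoidable, even for adaptive algorithms.

For every continuous $f$ and every dimension $n$, we determine the number of matrix–vector products needed to estimate $\operatorname{tr}f(A)$, up to powers of $\log n$ and a constant factor in the accuracy. For the log-determinant we obtain bounds that match up to constants. For the Gaussian-smoothed spectral density with width $\sigma$ and $L^1$ error $\varepsilon$, the complexity is
$$\Theta\big(\min\{n,\ \sigma^{-1}\sqrt{\log(1/\varepsilon)}+1/(n\sigma^2\varepsilon^2)\}\big).$$
For Wasserstein error $\varepsilon$ we prove the lower bound $\Omega(1/\varepsilon)$ for all $\varepsilon\ge1/n$, which was open for $n^{-1}\ll\varepsilon\ll n^{-1/6}$. The main tool is an exact formula for the likelihood of an adaptive transcript under a deformation of Haar measure.

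## 1. Introduction

An unknown real symmetric $n\times n$ matrix $A$ with $\|A\|\le1$ is accessed through queries $v\mapsto Av$. Algorithms may be randomized and adaptive, and may do arbitrary measurable computation between queries. Clearly $n$ queries always suffice. We write $c,C$ for positive absolute constants that may change from line to line.

For continuous $f:[-1,1]\to\mathbb R$, let $Q=Q(f,n,\varepsilon,\delta)$ be the least number of queries that suffices, for every such $A$, to estimate $n^{-1}\operatorname{tr}f(A)$ within $\varepsilon$ with probability at least $1-\delta$. We assume $e^{-n}\le\delta\le1/8$ and put
$$L=\log(1/\delta),\qquad E_d=\min_{\deg p\le d}\|f-p\|_{L^\infty[-1,1]},\qquad \deg_\varepsilon f=\min\{d:E_d\le\varepsilon\}.$$
Let $\mu_A$ be the uniform measure on the eigenvalues of $A$. The smoothed spectral density is $\phi_\sigma=\mu_A*g_\sigma$, where $g_\sigma$ is the $N(0,\sigma^2)$ density.

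### 1.1 Previous results

**Upper bounds.** The standard method applies the Girard–Hutchinson estimator to a polynomial approximation of $f$ [1]. It can be accelerated by low-rank deflation [2, 3] or by multilevel Monte Carlo [4].

Matti, He, Kressner and Lam [5] showed that their Chebyshev–Nyström++ method approximates $\phi_\sigma$ within $\varepsilon$ in $L^1[-1,1]$ using $O(\sigma^{-1}\varepsilon^{-1}\log\frac1{\sigma\varepsilon})$ queries. For Wasserstein-1 error $\varepsilon$, $O(1/\varepsilon)$ queries suffice once $n\ge\varepsilon^{-1}\operatorname{polylog}(1/\varepsilon)$ [6, 7].

**Lower bounds.**

- For $f(x)=x$, lower bounds on the number of probes are known [2, 8]. No degree is involved.
- For inverse powers of a Wishart matrix, $\Omega(n)$ queries are needed [9, 10], by a method from [11].
- For general $f$, Dereziński, Epperly and Meyer [12] extended the block Krylov reduction of [9]. If $E_t\ge\alpha\|f\|_\infty$ and $n\gtrsim t^6/\alpha^2$, then estimating $\operatorname{tr}f(A)$ within $5\|f(A)\|_F$ needs $\lfloor t/2\rfloor$ queries.
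- For Wasserstein error, Musco, Musco, Shah, Urschel and West [13] proved $\Omega(1/\varepsilon)$ when $n\gtrsim\varepsilon^{-6}$. Earlier bounds covered $\varepsilon\asymp1/n$. As they note, this leaves open the window $n^{-1}\ll\varepsilon\ll n^{-1/6}$.

The general bounds thus capture the degree alone, and only when it is a small power of $n$. To my knowledge, no earlier lower bound shows that degree and number of probes must multiply.

### 1.2 New results

Define
$$M(\varepsilon)=\max_{d\ge0:\ E_d>\varepsilon}\ (d+1)\Big(1+\frac{E_d^2\,L}{n\varepsilon^2}\Big),$$
with $\max\emptyset=0$. The second factor is the number of probes that Girard–Hutchinson needs for a function of size $E_d$.

**Theorem 1 (all spectral sums).** For every continuous $f$ and all $n,\varepsilon,\delta$ as above,
$$\frac{c}{\log n}\min\{n,M(C\varepsilon)\}\ \le\ Q(f,n,\varepsilon,\delta)\ \le\ \min\{n,\ CM(\varepsilon/2)\log^2n\}.$$

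The upper bound is attained by the multilevel estimator of [4], or by reading the matrix. The new part is the lower bound. Propositions 9–11 below are more precise and often lose no logarithms, as in the next result.

**Corollary 2 (log-determinant).** Let $2\le\kappa\le n^2$ and $\varepsilon\le c$. Estimating $\log\det A$ within $n\varepsilon$ for all $A$ with spectrum in $[1/\kappa,1]$ requires $c\min\{n,\sqrt\kappa L/(n\varepsilon^2)\}$ queries. In particular, additive error $\kappa^{1/4}$ requires $\Omega(n)$ queries. If $\sqrt\kappa\log(1/\varepsilon)\le n^{1-\gamma}$ for a fixed $\gamma\in(0,1)$, the complexity is
$$\Theta_\gamma\Big(\min\Big\{n,\ \sqrt\kappa\Big(\log\frac1\varepsilon+\frac{\log(1/\delta)}{n\varepsilon^2}\Big)\Big\}\Big).$$

**Theorem 3 (spectral densities).** Let $\varepsilon\le c$, and require success probability $7/8$. The following hold for every $n$.

1. Approximating $\mu_A$ within $\varepsilon$ in Wasserstein-1 distance requires $c\min\{n,1/\varepsilon\}$ queries.
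2. If $\sigma\le c$ and $\varepsilon\ge e^{-1/(8\sigma^2)}$, the complexity of approximating $\phi_\sigma$ within $\varepsilon$ in $L^1[-1,1]$ is
$$\Theta\Big(\min\Big\{n,\ \frac{\sqrt{\log(1/\varepsilon)}}{\sigma}+\frac1{n\sigma^2\varepsilon^2}\Big\}\Big).$$

The maximum of the last expression over $n$ is $\Theta(1/(\sigma\varepsilon))$. So the bound of [5] is optimal among dimension-free bounds, up to its logarithm. In each fixed dimension, however, the optimum is attained with no low-rank step.

These are worst-case statements about additive error. They do not limit the benefit of deflation on matrices with favorable spectra.

**Method.** We take $A$ to be the Hermitian part of a random unitary matrix. As with the Wishart matrices of [11], what remains unknown after each query is a smaller copy of the same ensemble. We derive two tools from this.

- Theorem 7 is an information inequality. Roughly, at spectral resolution $1/d$ a query yields only a $1/d$ fraction of the information in a full probe.
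- Theorem 8 shows that transcripts depend on each eigenvalue almost polynomially, even when the number of queries is nearly linear in $n$.

## 2. Classical facts

Integrals and $L^p$ norms on the circle use $d\theta/2\pi$. For a real function $u$ on the circle, $\hat u_j$ are its Fourier coefficients and $u[w]$ is its harmonic extension to the unit disc. We put $\|u\|_*^2=\sum_{j\ge1}j|\hat u_j|^2$. If $U$ has eigenvalues $e^{i\theta_j}$, then $\operatorname{tr}u(U)=\sum_ju(\theta_j)$.

Let $F(\theta)=f(\cos\theta)$, and let $\omega$ be its modulus of continuity. The best approximation of $F$ by trigonometric polynomials of degree at most $d$ has error $E_d$.

**(F1)** Jackson–Korneichuk [14]: $E_d\le\omega(\pi/(d+1))$.

**(F2)** See [15]. The de la Vallée Poussin operator $\mathcal V_d$ has Fourier multipliers in $[0,1]$, equal to $1$ for $|j|\le d$ and to $0$ for $|j|>2d$. Its uniform error is at most four times the best degree-$d$ error. If $u$ extends analytically to $|\operatorname{Im}\theta|<a$ with modulus at most $1$, that best error is at most $Ce^{-ad}$.

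In (F3)–(F6), $U$ is Haar distributed on $\mathrm U(N)$.

**(F3)** [16] $\operatorname{Var}\operatorname{tr}u(U)=\sum_{j\in\mathbb Z}\min(|j|,N)|\hat u_j|^2$.

**(F4)** For smooth real $u$, $\mathbb E e^{\operatorname{tr}u(U)}\le\exp(N\hat u_0+\|u\|_*^2)$. This is the strong Szegő theorem together with monotonicity of the normalized Toeplitz determinants [17].

**(F5)** For integers $1\le m\le N$ and $|w|<1$,
$$\mathbb E|\det(I-\bar wU)|^{-2m}=(1-|w|^2)^{-m^2}.$$
This follows from the Cauchy identity and orthonormality of Schur characters [18].

**(F6)** Hua's Poisson integral [19]: if $\|Z\|<1$, then
$$\mathbb E|\det(I-ZU)|^{-2N}=\det(I-ZZ^*)^{-N}.$$

We also use the Bretagnolle–Huber inequality [20]: the two error probabilities of any test between $P$ and $P'$ sum to at least $\frac12e^{-\mathrm{KL}(P\|P')}$.

## 3. Queries to a random unitary matrix

**Reduction.** Let $N=\lfloor n/2\rfloor$ and $U\in\mathrm U(N)$. Let $A$ be $(U+U^*)/2$, viewed as a real symmetric operator on $\mathbb R^{2N}$ and padded with a zero if $n$ is odd. Then
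$$\operatorname{tr}f(A)=2\operatorname{tr}F(U)+(n-2N)f(0).$$
A query to $A$ costs one query to $U$ and one to $U^*$. So it suffices to prove lower bounds for algorithms that query $U$ and $U^*$ and estimate $\operatorname{tr}F(U)$ within $n\varepsilon/2$.

**Transcripts.** Fix an algorithm with $q<N$ such queries, and put $m=N-q$. We may assume that it makes exactly $q$ queries, each a unit vector orthogonal to the subspace on which the queried operator is already known. To arrange this, subtract known components and replace redundant queries by new ones.

The transcript $\tau$, which includes the random seed, then determines $N\times q$ matrices $V$ and $Y=UV$ with orthonormal columns. Choose orthonormal complements $V_\perp,Y_\perp$. The unitaries consistent with $\tau$ are
$$U=YV^*+Y_\perp XV_\perp^*,\qquad X\in\mathrm U(m).$$

If $U$ is Haar, then $X$ is Haar conditionally on $\tau$. This follows by induction: each query reveals $Xe$ or $X^*e$ for a known unit vector $e$, and a Haar unitary conditioned on one column or row is Haar on the rest.

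Write $P_0$ and $\mathbb E_0$ for the law of $\tau$ and its expectation when $U$ is Haar. If $U$ instead has density $\rho$ with respect to Haar measure, then $\tau$ has density $\mathbb E_X\rho(U)$ with respect to $P_0$.

**The compression.** Put $H=V^*Y$ and $\chi(z)=\det(I-zH)$. In the basis $[V,V_\perp]$,
$$U=W\begin{pmatrix}I&0\\0&X\end{pmatrix},\qquad W=\begin{pmatrix}H&W_{12}\\W_{21}&W_{22}\end{pmatrix},$$
where $W$ is a unitary determined by $\tau$. For $|z|<1$ define
$$R=z(I-zH)^{-1}W_{12},\qquad Z=zW_{22}+zW_{21}R.$$
Then
$$\det(I-zU)=\chi(z)\det(I-ZX),\qquad I-Z^*Z=(1-|z|^2)(I+R^*R).\tag{1}$$
The first identity is a Schur complement. The second follows by taking norms in $zW(Ry,y)=(Ry,Zy)$. In particular $\|Z\|<1$.

**Lemma 4.** Let $m\ge2$ and $|z|<1$. For real $|s|\le m/4$,
$$\mathbb E_0|\chi(z)|^{2s}\le e^{4qs^2/m}.$$
Moreover $\mathbb E_0|\log\chi(z)|^2\le2q/m$, where $\log\chi(z)=-\sum_{j\ge1}z^j\operatorname{tr}H^j/j$.

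*Proof.* Use a subscript $t$ for the objects after $t$ queries. By the Schur complement formula, the next query multiplies $\chi_t(z)$ by $1-e^*Z_tX_te$ if it goes to $U$. It multiplies it by $1-(X_t^*e)^*Z_te$ if it goes to $U^*$.

Given the past, either factor is distributed as $1-a\xi_1$. Here $0\le a<1$ is known, and $\xi$ is uniform on the unit sphere of $\mathbb C^{m'}$ with $m'=N-t\ge m$.

Write $(x)_j$ for the rising factorial, so that $\mathbb E|\xi_1|^{2j}=j!/(m')_j$. Phase invariance and Gauss's hypergeometric sum give
$$\mathbb E|1-a\xi_1|^{2s}=\sum_{j\ge0}\frac{(-s)_j^2\,a^{2j}}{j!\,(m')_j}\le\frac{\Gamma(m')\Gamma(m'+2s)}{\Gamma(m'+s)^2}\le e^{4s^2/m}.$$
The last step uses $(\log\Gamma)''(x)\le2/x$ for $x\ge1$. Multiplying over the $q$ steps proves the first claim.

The increments $\log(1-a\xi_1)$ are martingale differences with second moment at most $\sum_jj^{-2}\mathbb E|\xi_1|^{2j}\le2/m$. This proves the second claim. ∎

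## 4. An exactly solvable family

Fix $1\le q<N$ and $m=N-q$. For $|w|<1$, give $U$ the density
$$\rho_w(U)=(1-|w|^2)^{m^2}\,|\det(I-\bar wU)|^{-2m}.$$
This is a probability density by (F5). Note that its exponent is matched to the query budget. Let $P_w$ be the law of the transcript, and let $\mathbb E_w$ denote expectation in this model.

The next lemma says that, on average, $m$ eigenvalues follow the Poisson kernel at $w$ and $q$ form a uniform background. Put
$$S=\sum_{d=0}^{n-1}E_d^2.$$

**Lemma 5.** If $N\le n$ and $U$ has density $\rho_w$, then
$$\Pr\big(|\operatorname{tr}F(U)-qF[0]-mF[w]|\ge x\big)\le4e^{-cx^2/S}.$$

*Proof.* The function $-2m\log|1-\bar we^{i\theta}|$ has mean zero and Fourier coefficients $m\bar w^j/j$ for $j\ge1$. Apply (F4) to its sum with a real trigonometric polynomial $u$. This gives
$$\mathbb E_we^{\operatorname{tr}u(U)}\le\exp\big(qu[0]+mu[w]+\|u\|_*^2\big).\tag{2}$$
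Replacing $u$ by $su$ and letting $s\to0^\pm$ shows that $\mathbb E_w\operatorname{tr}u(U)=qu[0]+mu[w]$. By approximation, this formula holds for all continuous $u$.

Write $F=u+g$, where $u$ is the best approximation of degree $n-1$. The best degree-$d$ error of $u$ is at most $2E_d$ for $d<n$. Hence
$$\|u\|_*^2=\sum_{d<n}\sum_{j>d}|\hat u_j|^2\le2S.$$
By (2), $\operatorname{tr}u(U)$ is subgaussian with variance proxy $CS$.

For $g$, note that the eigenvalue density is a squared Vandermonde determinant times a product weight. By Andréief's identity, $\mathbb E_we^{s\operatorname{tr}g(U)}$ is the determinant of the Gram matrix of the first $N$ orthonormal polynomials with the extra weight $e^{sg}$. The trace of this Gram matrix is $\mathbb E_w\operatorname{tr}e^{sg}(U)$. So the AM–GM inequality gives
$$\mathbb E_we^{s\operatorname{tr}g(U)}\le\big(N^{-1}\mathbb E_w\operatorname{tr}e^{sg}(U)\big)^N.$$
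By Hoeffding's lemma, $\operatorname{tr}g(U)$ is subgaussian with variance proxy $NE_{n-1}^2\le S$. A union bound finishes the proof. ∎

**Lemma 6 (exact likelihood).** For every $q$-query algorithm,
$$\frac{dP_w}{dP_0}=\det G(w)^{-m},\qquad G(w)=(1+|w|^2)I-\bar wH-wH^*.$$

*Proof.* We have
$$(I-\bar wU)[V,V_\perp]=[V-\bar wY,\ V_\perp-\bar wY_\perp X].$$
The first block has Gram matrix $G(w)\succeq(1-|w|)^2I$. Let the $N\times m$ matrix $\Theta$ be an orthonormal basis for the orthogonal complement of its range. Put $B_1=\Theta^*V_\perp$ and $B_2=\bar w\Theta^*Y_\perp$. Then
$$|\det(I-\bar wU)|^2=\det G(w)\,|\det(B_1-B_2X)|^2.$$
Since $\Theta^*V=\bar w\Theta^*Y$,
$$B_1B_1^*-B_2B_2^*=I-\Theta^*VV^*\Theta-|w|^2(I-\Theta^*YY^*\Theta)=(1-|w|^2)I.$$
Thus $B_1$ is invertible and $\|B_1^{-1}B_2\|<1$. By (F6) in dimension $m$,
$$\mathbb E_X|\det(B_1-B_2X)|^{-2m}=\det(B_1B_1^*-B_2B_2^*)^{-m}=(1-|w|^2)^{-m^2}.$$
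This cancels the normalizing constant of $\rho_w$. ∎

**Theorem 7 (information inequality).** For every $q$-query algorithm and all $|w|,|w'|<1$,
$$\mathrm{KL}(P_w\|P_{w'})\le q(N-q)\,\frac{|w-w'|^2}{1-|w|^2}.$$

*Proof.* Write $G=G(w)$ and $\eta=w'-w$. Then
$$G(w')=G+\bar\eta(wI-H)+\eta(wI-H)^*+|\eta|^2I.$$
Differentiate the identity $\mathbb E_0\det G(w)^{-m}=1$ with respect to $\bar w$. This is allowed because $\|H\|\le1$ and $G\succeq(1-|w|)^2I$. We get $\mathbb E_w\operatorname{tr}[G^{-1}(wI-H)]=0$, and therefore
$$\mathbb E_w\operatorname{tr}[G^{-1}G(w')]=q+|\eta|^2\,\mathbb E_w\operatorname{tr}G^{-1}.$$
Taking $w'=0$, where $G(0)=I$, yields $\mathbb E_w\operatorname{tr}G^{-1}=q/(1-|w|^2)$.

For general $w'$, the eigenvalues of $G^{-1}G(w')$ are positive. Using $\log x\le x-1$,
$$\mathrm{KL}(P_w\|P_{w'})=m\,\mathbb E_w\log\det[G^{-1}G(w')]\le m|\eta|^2\,\mathbb E_w\operatorname{tr}G^{-1}=\frac{mq|\eta|^2}{1-|w|^2}.\qquad∎$$

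## 5. A polynomial method in nearly linear dimension

Let $\nu$ be a continuous probability density on the circle. Let $\mathcal D_\nu$ be the law of
$$\Omega\big(\operatorname{diag}(e^{i\theta_1},\dots,e^{i\theta_\ell})\oplus U_0\big)\Omega^*.$$
Here the $\theta_j$ have density $\nu$, the matrices $U_0\in\mathrm U(N_0)$ and $\Omega\in\mathrm U(\ell+N_0)$ are Haar, and all are independent.

**Theorem 8.** There is an absolute constant $C_1$ with the following property. Let $k,q\ge1$ be integers, and suppose $\hat\nu_j=\hat\nu'_j$ for $|j|\le(k-1)q$. Then the transcripts of any $q$-query algorithm under $\mathcal D_\nu$ and $\mathcal D_{\nu'}$ have total variation distance at most
$$\ell\,\|\nu-\nu'\|_1\,(C_1kq/N_0)^{k/2}.$$

*Proof.* We take $C_1\ge256$. The bound is trivial unless $kq\le N_0/256$, which we now assume.

**Step 1: reduction to one eigenvalue.** Change the law of the $\theta_j$ from $\nu$ to $\nu'$ one at a time. At each change, a simulator can draw the other $\ell-1$ eigenvalues and the outer rotation itself. It answers each query with one query to a Haar conjugate of $e^{i\theta}\oplus U_0$. So it suffices to treat $\ell=1$. Put $N=N_0+1$ and $m=N-q\ge N_0/2$.

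By Weyl's integration formula, $\mathcal D_\nu$ then has density
$$\sum_j\nu(\arg\lambda_j)\prod_{i\ne j}|\lambda_i-\lambda_j|^{-2}$$
with respect to Haar measure, where the $\lambda_j$ are the eigenvalues of $U$. At every $U$ with simple spectrum, this is the limit as $r\uparrow1$ of
$$\int\nu(\theta)\,(1-r^2)\,|\det(I-re^{-i\theta}U)|^{-2}\,\frac{d\theta}{2\pi},\tag{3}$$
because the Poisson kernel is an approximate identity. Each function (3) is a probability density by (F5). By Scheffé's lemma the convergence holds in $L^1$. It therefore suffices to prove the bound for the densities (3), uniformly in $r$.

**Step 2: the likelihood.** Let $\xi$ be an independent uniform unit vector in $\mathbb C^m$. Expand $\det(I-ZX)^{-1}=\sum_j\operatorname{tr}\operatorname{Sym}^j(ZX)$. Schur orthogonality gives
$$\mathbb E_X|\det(I-ZX)|^{-2}=\sum_j\frac{\operatorname{tr}\operatorname{Sym}^j(Z^*Z)}{\dim\operatorname{Sym}^j\mathbb C^m}=\sum_j\mathbb E_\xi\|Z\xi\|^{2j}=\mathbb E_\xi\frac1{1-\|Z\xi\|^2}.$$
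By (1), the transcript density under (3) is $\int\nu(\theta)\,\mathbb E_\xi[1/\psi(re^{-i\theta})]\,\frac{d\theta}{2\pi}$, where
$$\psi(z)=|\chi(z)|^2(1+\|R\xi\|^2)=|\chi(z)|^2+|z|^2\|\operatorname{adj}(I-zH)W_{12}\xi\|^2.$$
For fixed $|z|$, this is a trigonometric polynomial of degree at most $q$ in $\arg z$.

**Step 3: $\psi$ is close to $1$.** In this step, $\|\cdot\|_p$ is the $L^p$ norm over $P_0$ and $\xi$. Let $p=2k$, so that $pq\le m/64$. We claim that, uniformly in $|z|<1$,
$$\|\psi-1\|_p\le C\sqrt{pq/m},\qquad\|1/\psi\|_2\le C.\tag{4}$$
The second bound follows from $\psi\ge|\chi|^2$ and Lemma 4 with $s=-2$.

For the first, put $y=\log|\chi|^2$ and $s=\sqrt{pm/q}$, so that $p\le s\le m/8$. We have
$$|e^y-1|^p\le|y|^pe^{p|y|}\le(p/s)^pe^{2s|y|}.$$
Lemma 4 gives $\mathbb E_0e^{2s|y|}\le2e^{16p}$. Hence $\||\chi|^2-1\|_p\le C\sqrt{pq/m}$.

Next let $T=(I-zH)^{-1}$. Since $W_{12}W_{12}^*=I-HH^*$,
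$$RR^*\preceq T(I-|z|^2HH^*)T^*=T+T^*-I.$$
Also $\operatorname{tr}T=q-z\chi'/\chi$. It follows that
$$|\chi|^2\|R\|_F^2\le q|\chi|^2+2|\chi|\,|z\chi'|.$$
Lemma 4 gives $\|\chi(z)\|_{2p}\le C$ for all $|z|<1$. Bernstein's inequality extends by duality to polynomials with values in a Banach space, so $\|z\chi'(z)\|_{2p}\le Cq$.

Finally, the singular value decomposition and Minkowski's inequality give
$$(\mathbb E_\xi\|R\xi\|^{2p})^{1/p}\le\|R\|_F^2\,(\mathbb E|\xi_1|^{2p})^{1/p}\le\|R\|_F^2\,p/m.$$
Thus $\|\psi-|\chi|^2\|_p\le Cpq/m$, and (4) follows.

**Step 4: truncation.** Write
$$\frac1\psi=\sum_{j<k}(1-\psi)^j+\frac{(1-\psi)^k}{\psi}.$$
The sum has degree at most $(k-1)q$ in $\theta$, so it integrates to zero against $\nu-\nu'$. By Cauchy–Schwarz and (4), the last term has expected absolute value at most $C(Ckq/m)^{k/2}$ for every $\theta$. Integrating against $|\nu-\nu'|$ proves the theorem. ∎

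## 6. Spectral sums

If $E_0>\varepsilon$, then $Q\ge1$, as multiples of the identity show. We use this whenever a claimed lower bound is $O(1)$. In particular, we may assume $n$ is large when proving lower bounds.

### 6.1 The upper bound

**Proposition 9.** Let $e_j=E_{2^j-1}$, let $J$ be the first index with $e_J\le\varepsilon/2$, and let $\Sigma=\sum_{j<J}2^{j/2}e_j$. Then
$$Q\le C\big(\deg_{\varepsilon/2}f+\Sigma^2L/(n\varepsilon^2)\big).$$

*Proof.* Let $p_j$ be the best approximation of degree $2^j-1$. The polynomial $p_0$ is constant, and $\|p_{j+1}-p_j\|_\infty\le2e_j$. For each $j<J$, estimate $n^{-1}\operatorname{tr}(p_{j+1}-p_j)(A)$ by averaging $n^{-1}g^\top(p_{j+1}-p_j)(A)g$ over
$$s_j=\big\lceil C'Le_j2^{-j/2}\Sigma/(n\varepsilon^2)\big\rceil$$
independent standard Gaussian vectors $g$. Add the estimates to $p_0$.

The bias is at most $\varepsilon/2$. The random error is a centered Gaussian quadratic form. Its matrix has squared Frobenius norm at most $\sum_j4e_j^2/(ns_j)\le4\varepsilon^2/(C'L)$. Its operator norm is at most $\max_j2e_j/(ns_j)\le4\varepsilon/(C'L)$, since $\Sigma\ge2^{j/2}\varepsilon/2$.

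For large $C'$, the Hanson–Wright inequality bounds this error by $\varepsilon/2$ with probability $1-\delta$. The cost is at most $\sum_{j<J}2^{j+1}s_j$, and $2^{J-1}\le\deg_{\varepsilon/2}f$ when $J\ge1$. ∎

### 6.2 Degree times probes

**Proposition 10.** There is an absolute constant $C_0$ such that, if $1/n\le h\le\pi$ and $\omega(h)\ge C_0\varepsilon$, then
$$Q\ge c\min\Big\{n,\ \frac{\omega(h)^2}{h}\cdot\frac L{n\varepsilon^2},\ \frac{\omega(h)^2}h\cdot\frac nS\Big\}.$$

*Proof.* Write $\omega=\omega(h)$. We first show that for every $0<t\le\omega/3$ there are $w,w'$ in the open disc with
$$|F[w]-F[w']|\ge t,\qquad\frac{|w-w'|^2}{1-|w|^2}\le\frac{900\,ht^2}{\omega^2}.\tag{5}$$

Choose points $\zeta,\zeta'$ of the unit circle, at arc distance at most $h$, where the values of $F$ differ by $\omega$. Let $w_0=(1-h/4)\zeta$. One of the two points, say $\zeta_*$, satisfies $|F[w_0]-F[\zeta_*]|\ge\omega/2$. Also $|w_0-\zeta_*|\le5h/4$.

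The path $w(s)=\zeta_*+s^2(w_0-\zeta_*)$ satisfies $1-|w(s)|\ge s^2h/4$ for $0\le s\le1$. By continuity, $|F[w(1)]-F[w(s_0)]|\ge\omega/3$ for some $s_0>0$. Divide $[s_0,1]$ into $k=\lfloor\omega/(3t)\rfloor\ge\omega/(6t)$ equal intervals. Across one of them, say $[s',s]$, the harmonic extension changes by at least $t$. Since $|w(s)-w(s')|\le5hs/(2k)$, the points $w=w(s)$ and $w'=w(s')$ satisfy (5).

Now take an optimal algorithm. The median of 25 independent runs fails with probability at most $(4\delta)^{25/2}\le\delta^4$. This gives a unitary algorithm with $q=50Q$ queries. We may assume $q\le N/2$, so that $m\ge n/6$.

For $1\le L'\le L$ and a large constant $C_2$, put
$$t=C_2\max\{\varepsilon,\sqrt{SL'}/n\}.$$
Suppose that $t\le\omega/3$, and take $w,w'$ from (5). The centers in Lemma 5 for $\rho_w$ and $\rho_{w'}$ differ by at least $mt$. Under either density, $\operatorname{tr}F(U)$ is within $mt/4$ of its center except with probability $e^{-4L'}$. The estimation error $n\varepsilon/2$ is less than $mt/4$.

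Thresholding at the midpoint therefore tests $P_w$ against $P_{w'}$ with both error probabilities at most $2e^{-4L'}$. Bretagnolle–Huber gives $\mathrm{KL}(P_w\|P_{w'})\ge4L'-\log8\ge L'$. By Theorem 7 and (5),
$$q\ge\frac{c\,\omega^2L'}{nht^2}\ge c\,\frac{\omega^2}h\min\Big\{\frac{L'}{n\varepsilon^2},\frac nS\Big\}.\tag{6}$$

It remains to choose $L'$. Set $C_0=3C_2$ and $L_*=n^2\omega^2/(C_0^2S)$. The condition $t\le\omega/3$ is equivalent to $L'\le L_*$.

- If $L_*\ge1$, take $L'=\min(L,L_*)$. Since $L_*/(n\varepsilon^2)\ge n/S$, (6) gives the claim.
- If $L_*<1$, then $\omega^2n/(hS)<C_0^2/(nh)\le C_0^2$, and the claim follows from $Q\ge1$. ∎

We record a consequence. Let $\Lambda$ be the maximum of $\omega(h)^2/h$ over the values of $h$ allowed in Proposition 10, or $0$ if there are none. By (F1),
$$(d+1)E_d^2\le\pi\Lambda\quad\text{whenever }d<n\text{ and }E_d\ge C_0\varepsilon.\tag{7}$$
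Consequently
$$S\le C_0^2n\varepsilon^2+\pi\Lambda(1+\log n).\tag{8}$$
Since $L\le n$, Proposition 10 implies
$$Q\ge c\min\Big\{\frac n{\log n},\ \frac{\Lambda L}{n\varepsilon^2}\Big\}.\tag{9}$$

### 6.3 Degree

**Proposition 11.** There is an absolute constant $C_3\ge C_0$ such that, with $D=\deg_{C_3\varepsilon}f$,
$$Q\ge c\min\{n,D\}/\log n.$$
Moreover $Q\ge c_\gamma\min\{n^{1-\gamma},D\}$ for every $\gamma\in(0,1)$.

*Proof.* Let $1\le d\le n$ be an integer with $4d<D$. Then $\omega(1/d)\ge E_{4d}>C_3\varepsilon$ by (F1). It suffices to show that $Q\ge cd/\log n$, and that $Q\ge c_\gamma d$ when $d\le n^{1-\gamma}$.

If $\omega(1/d)\ge\sqrt n\,\varepsilon$, then (9) gives $Q\ge c\min\{n/\log n,d\}$. If $S\ge2C_0^2n^2\varepsilon^2$, then (8) and (9) give $Q\ge cn/\log n$. Either conclusion is enough. So assume
$$\omega(1/d)<\sqrt n\,\varepsilon,\qquad S<2C_0^2n^2\varepsilon^2.\tag{10}$$

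We use moment-matching measures obtained by duality, as in [9, 12], and localize them to control sampling noise. By Hahn–Banach there is a signed measure $\mu$ on the circle, of total variation $1$, that annihilates trigonometric polynomials of degree at most $4d$ and has $\int F\,d\mu=E_{4d}$. Let
$$K(\theta)=\Big(\frac{\sin(d\theta/2)}{d\sin(\theta/2)}\Big)^2.\tag{11}$$
This has degree $d-1$. With $|\theta|$ denoting distance on the circle, $\int K^2\ge c/d$ and $\int K^2(1+d^2|\theta|^2)\le C/d$.

Each measure $\mu_\alpha=K(\cdot-\alpha)^2\mu$ annihilates degree $2d$. Averaging over $\alpha$ shows that for some $\alpha$,
$$\int F\,d\mu_\alpha>cE_{4d}\int(1+d^2|\theta-\alpha|^2)\,d|\mu_\alpha|.$$
The positive and negative parts of $\mu_\alpha$ have equal mass. Normalize them, and convolve both with a sufficiently narrow Poisson kernel. This gives continuous probability densities $\nu_\pm$ with equal Fourier coefficients up to order $2d$, and
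$$\int F(\nu_+-\nu_-)\ge cE_{4d}\,v,\qquad v:=\int(1+d^2|\theta-\alpha|^2)(\nu_++\nu_-)\ge2.$$
Since $|F(\theta)-F(\alpha)|\le(1+d|\theta-\alpha|)\,\omega(1/d)$, the variance of $F$ under either density is at most $2\omega(1/d)^2v$.

Draw $U$ from $\mathcal D_{\nu_\pm}$ with $\ell=\lfloor N/2\rfloor$ and $N_0=N-\ell$. The two means of $\operatorname{tr}F(U)$ differ by at least $cC_3n\varepsilon v$. By (F3), the Haar block contributes variance
$$\sum_{0\le i<N_0}\ \sum_{|j|>i}|\hat F_j|^2\le S.$$
So by (10), both standard deviations are at most $Cn\varepsilon\sqrt v$.

For large $C_3$, Chebyshev's inequality shows that the algorithm identifies the sign with probability at least $3/4$ in each case. Its two transcript laws, with $q=2Q$, are thus at total variation distance at least $1/2$. By Theorem 8, for every integer $k\ge1$,
$$kq>2d\qquad\text{or}\qquad2\ell\,(C_1kq/N_0)^{k/2}\ge\tfrac12.$$
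Taking $k=\lceil2\log(4n)\rceil$ gives $q\ge cd/\log n$ in both cases. If $d\le n^{1-\gamma}$, take $k=\lceil4/\gamma\rceil$. For $n$ large in terms of $\gamma$, the second alternative is then incompatible with $kq\le2d$. Hence $q>2d/k$. ∎

### 6.4 Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* For the upper bound, we may assume $\deg_{\varepsilon/2}f\le n$, since $M(\varepsilon/2)\ge\deg_{\varepsilon/2}f$. Then $J\le C\log n$ in Proposition 9. The bound follows from $\Sigma^2\le J^2\max_{j<J}2^je_j^2$.

For the lower bound, let $D=\deg_{C_3\varepsilon}f$. If $D>n$, Proposition 11 gives $Q\ge cn/\log n$. Otherwise (7) gives $M(C_3\varepsilon)\le D+C\Lambda L/(n\varepsilon^2)$. Now combine Proposition 11 with (9). ∎

*Proof of Corollary 2.* After an affine change of variable,
$$F(\theta)=\text{const}+\log|1-\beta e^{i\theta}|^2=\text{const}-2\sum_{j\ge1}\frac{\beta^j}j\cos j\theta,\qquad\beta=\frac{\sqrt\kappa-1}{\sqrt\kappa+1}.$$
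Truncating the series bounds $E_d$ from above. Evaluating $F-\mathcal V_dF$ at $0$ and using (F2) bounds it from below. Thus
$$\tfrac12\sum_{j>2d}\beta^j/j\le E_d\le2\sum_{j>d}\beta^j/j.$$
Since $\log(1/\beta)\asymp\kappa^{-1/2}$,
$$ce^{-Cd/\sqrt\kappa}\le E_d\le C\Big(1+\log_+\frac{\sqrt\kappa}{d+1}\Big)e^{-cd/\sqrt\kappa}.$$
Hence $\deg_\varepsilon f\asymp\sqrt\kappa\log(1/\varepsilon)$ for small $\varepsilon$, and both $S$ and $\Sigma^2$ are at most $C\sqrt\kappa$. Also $F(h)-F(0)\ge c$ for $h=\kappa^{-1/2}\ge1/n$. Propositions 9–11 give all the claims. ∎

## 7. Spectral densities

### 7.1 Resolution

**Proposition 12.** There is an absolute constant $\eta_0>0$ with the following property. Let $b\ge1$. Suppose that, with probability $7/8$, an algorithm returns a linear functional $\tilde\mu$ such that $|\tilde\mu(\varphi)-\mu_A(\varphi)|\le\eta_0$ for all $b$-Lipschitz $\varphi$ with $|\varphi|\le1$. Then it makes at least $c\min\{n,b\}$ queries.

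*Proof.* We use Assouad's method [20]. Let $d=\lfloor c_1\min\{n,b\}\rfloor$ for a small constant $c_1$. At least one query is needed, so we may assume $d$ is large.

Let $\alpha_j=2\pi j/d$ and $K_j=K(\cdot-\alpha_j)$, with $K$ from (11). Then $\sum_{j\bmod d}K_j=1$ and $\int K_j=1/d$. Let $\mathcal J=\{j:\pi/4\le\alpha_j\le3\pi/4\}$, so that $|\mathcal J|\ge d/5$. For $s\in\{\pm1\}^{\mathcal J}$, define the even probability density
$$\nu_s(\theta)=1+\cos(3d\theta)\sum_{j\in\mathcal J}s_j\big(K_j(\theta)+K_{-j}(\theta)\big).$$
Draw $s$ uniformly. Then draw $U\sim\mathcal D_{\nu_s}$ with $\ell=\lfloor N/2\rfloor$ and $N_0=N-\ell$.

*The algorithm recovers most signs.* For $\theta\in[0,\pi]$, put $\varphi_j(\cos\theta)=\cos(3d\theta)$ if $|\theta-\alpha_j|\le\pi/(6d)$, and $0$ otherwise. These functions have disjoint supports. Every sum $\sum_j\pm\varphi_j$ is bounded by $1$ and is $6d$-Lipschitz. So on success we obtain estimates $\tilde x_j$ of $x_j=\operatorname{tr}\varphi_j((U+U^*)/2)$ with
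$$\sum_j|\tilde x_j-x_j|\le n\eta_0/2.$$

We have $K_j\ge0.97$ when $|\theta-\alpha_j|\le\pi/(6d)$, so the other kernels sum to at most $0.03$ there. With $a_j=N\int\varphi_j(\cos\theta)\,\frac{d\theta}{2\pi}$, it follows that
$$s_j\big(\mathbb E[x_j\mid s]-a_j\big)\ge\frac{\ell}{7d}.$$
By independence and (F3), $\operatorname{Var}(x_j\mid s)\le N/d$.

Guess $s_j$ to be the sign of $\tilde x_j-a_j$. A wrong guess requires $|x_j-\mathbb E[x_j\mid s]|$ or $|\tilde x_j-x_j|$ to be at least $\ell/(14d)$. For small $c_1$, the first event has probability at most $1/16$. For small $\eta_0$, the second occurs for at most $|\mathcal J|/16$ indices when the algorithm succeeds. So the expected fraction of wrong signs is at most $1/4$.

*This requires many queries.* Let $q$ be the number of unitary queries. We may assume $q\le2d$. Flipping one sign changes $\nu_s$ by at most $4/d$ in $L^1$, and only at frequencies above $2d$. By Theorem 8 with $k=2$, it changes the transcript law by at most $8C_1q/d$ in total variation. So each guess is wrong with probability at least $\frac12(1-8C_1q/d)$. Therefore $q\ge d/(16C_1)$. ∎

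Part 1 of Theorem 3 follows by taking $b=\eta_0/\varepsilon$. We now prove part 2. Let $Q_\sigma$ denote the complexity in question.

### 7.2 The first term of the lower bound

Run the algorithm on $A/2$, and extend its output $\tilde\phi$ by zero outside $[-1,1]$. The true density has mass at most $e^{-1/(8\sigma^2)}\le\varepsilon$ there. So on success the $L^1(\mathbb R)$ error is at most $2\varepsilon$.

Fix a real even Schwartz function $u$ with $\int u=1$ and Fourier support in $[-1,1]$. Let $B=\sigma^{-1}\sqrt{\log(1/\varepsilon)}$ and $u_B(x)=Bu(Bx)$, and put
$$\tilde u=\sum_{j\ge0}\frac{(-\sigma^2/2)^j}{j!}\,u_B^{(2j)}.$$
Taking Fourier transforms shows that $\tilde u*g_\sigma=u_B$. Bernstein's inequality in $L^1$ gives $\|\tilde u\|_1\le Ce^{\sigma^2B^2/2}=C\varepsilon^{-1/2}$.

Given $\varphi$ as in Proposition 12, extend it by its endpoint values and put $\varphi_2(y)=\varphi(2y)$. Define $\tilde\mu(\varphi)=\int(\varphi_2*\tilde u)\,\tilde\phi$. Then
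$$|\tilde\mu(\varphi)-\mu_A(\varphi)|\le2\varepsilon\|\tilde u\|_1+\|\varphi_2*u_B-\varphi_2\|_\infty\le C\sqrt\varepsilon+Cb/B.$$
This is at most $\eta_0$ for $b=cB$ and small $\varepsilon$. Proposition 12 yields
$$Q_\sigma\ge c\min\big\{n,\ \sigma^{-1}\sqrt{\log(1/\varepsilon)}\big\}.\tag{12}$$

### 7.3 The second term of the lower bound

**Lemma 13.** For Haar $U\in\mathrm U(N)$, smooth real $u$, and any algorithm with $q\le N-2$ queries,
$$\operatorname{Var}\mathbb E[\operatorname{tr}u(U)\mid\tau]\le\frac{8q}{N-q}\|u'\|_1^2.$$

*Proof.* Averaging over the phase of $X$ gives $\mathbb E[\operatorname{tr}U^j\mid\tau]=\operatorname{tr}H^j$ for $j\ge1$. So the centered conditional mean is $2\operatorname{Re}\sum_{j\ge1}\hat u_j\operatorname{tr}H^j$. For $r<1$,
$$\sum_{j\ge1}r^j\hat u_j\operatorname{tr}H^j=i\int u'(\theta)\log\chi(re^{-i\theta})\,\frac{d\theta}{2\pi}.$$
Apply Minkowski's inequality and Lemma 4, and let $r\uparrow1$. ∎

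Repeat an optimal algorithm a constant number of times, and select an output within $2\varepsilon$ of a majority of the outputs. This achieves error $3\varepsilon$ with failure probability below any prescribed constant. It uses $q\le CQ_\sigma$ unitary queries.

Let $N_1=\lceil C_4\max\{q,1/\sigma\}\rceil$ for a large constant $C_4$. If $N_1>N$, then $Q_\sigma\ge cn$, either directly or by (12), and we are done.

Otherwise let $U$ be the direct sum of $k=\lfloor N/N_1\rfloor$ independent Haar blocks of size $N_1$, padded with an identity. Simulate each query by one query to every block, normalized as in Section 3. By the same induction as there, the unknown parts of the blocks are independent and Haar given the joint transcript $\tau$. Lemma 13 applies to each block, with the other blocks treated as part of the random seed.

For $|t|\le1/2$ put $u(\theta)=\exp(-(t-\cos\theta)^2/(2\sigma^2))$ and $T=\operatorname{tr}u(U)$. Then $\phi_\sigma(t)$ equals $2T/(n\sigma\sqrt{2\pi})$ plus a known constant. Uniformly in $t$,
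$$\|u\|_1\le C\sigma,\qquad\|u\|_2^2\asymp\sigma,\qquad\|u'\|_1\le1,\qquad\|u'\|_2^2\le C/\sigma.$$

Since $|\hat u_j|\le C\sigma$, the frequencies $|j|\le c/\sigma$ carry at most half of $\|u\|_2^2$. By (F3), each block therefore contributes variance at least $c$. For large $C_4$, Lemma 13 and the law of total variance give
$$\mathbb E\operatorname{Var}(T\mid\tau)\ge ck.$$
Also $\|u\|_*^2\le\|u\|_2\|u'\|_2\le C$, so (F4) gives $\mathbb E(T-\mathbb ET)^4\le Ck^2$.

Let $T'$ be a conditionally independent copy of $T$ given $\tau$. Then $\mathbb E(T-T')^2\ge ck$ and $\mathbb E(T-T')^4\le Ck^2$. By the Paley–Zygmund inequality, $|T-T'|\ge c\sqrt k$ with constant probability. By symmetry, every estimate of $T$ based on $\tau$ errs by at least $c\sqrt k$ with probability at least some absolute constant $c_2$.

Consider the set of $t\in[-\frac12,\frac12]$ at which the density estimate errs by at least $c\sqrt k/(n\sigma)$. Its expected measure is at least $c_2$. So it has measure at least $c_2/2$ with probability at least $c_2/2$. Prescribing a failure probability below $c_2/2$, we obtain
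$$\varepsilon\ge\frac{c\sqrt k}{n\sigma}\ge\frac c{\sigma\sqrt{nN_1}}.$$
Since $1/\sigma\le N$, (12) gives $N_1\le CQ_\sigma$. Therefore $Q_\sigma\ge c/(n\sigma^2\varepsilon^2)$. Together with (12), this proves the lower bound.

### 7.4 The upper bound

Regard $\theta\mapsto g_\sigma(\cdot-\cos\theta)$ as an analytic function with values in $L^1(\mathbb R)$ or $L^2(\mathbb R)$. For $|\operatorname{Im}\theta|\le a\le1$, its norm is at most $e^{a^2/\sigma^2}$ in $L^1$ and $C\sigma^{-1/2}e^{a^2/\sigma^2}$ in $L^2$.

Applying $\mathcal V_{d_j}$ with $d_j=2^j\lceil1/\sigma\rceil$ gives a function $p_j(t,x)$ that is a polynomial of degree at most $2d_j$ in $x=\cos\theta$. Apply (F2) to each bounded linear functional, with $a=d_j\sigma^2/2$. For $d_j\le2/\sigma^2$ and $|x|\le1$, this gives
$$\|p_j(\cdot,x)-g_\sigma(\cdot-x)\|_1\le Ce^{-d_j^2\sigma^2/4},\qquad\|p_j(\cdot,x)-g_\sigma(\cdot-x)\|_2\le C\sigma^{-1/2}e^{-d_j^2\sigma^2/4}.$$
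Let $J$ be the first index for which the first bound is at most $\varepsilon/2$. Then $d_J\le C\sigma^{-1}\sqrt{\log(1/\varepsilon)}$, and the assumptions on $\sigma$ and $\varepsilon$ ensure $d_J\le2/\sigma^2$.

Put $\Delta_0=p_0$ and $\Delta_j=p_j-p_{j-1}$. Then $\|\Delta_j(\cdot,x)\|_2^2\le C8^{-j}/\sigma$. For $j\le J$, estimate $n^{-1}\operatorname{tr}\Delta_j(t,A)$ with
$$s_j=\lceil C'4^{-j}/(n\sigma\varepsilon^2)\rceil$$
Gaussian probes. As in [5], the same probes and the same products with $A$ serve every $t$.

The bias is at most $\varepsilon/2$ in $L^1$. The expected squared $L^2$ norm of the random error is at most
$$\sum_{j\le J}\frac{2}{ns_j}\sup_x\|\Delta_j(\cdot,x)\|_2^2\le\frac{\varepsilon^2}{64}$$
for large $C'$. By Cauchy–Schwarz and Markov's inequality, its $L^1[-1,1]$ norm is at most $\varepsilon/2$ with probability $7/8$. The cost is
$$\sum_{j\le J}2d_js_j\le C\Big(d_J+\frac1{n\sigma^2\varepsilon^2}\Big).$$
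Together with the trivial bound $n$, this completes the proof of Theorem 3. ∎

## References

1. I. Han, D. Malioutov, H. Avron, J. Shin. Approximating spectral sums of large-scale matrices using stochastic Chebyshev approximations. *SIAM J. Sci. Comput.*, 2017.
2. R. Meyer, C. Musco, C. Musco, D. Woodruff. Hutch++: Optimal stochastic trace estimation. SOSA 2021.
3. T. Chen, E. Hallman. Krylov-aware stochastic trace estimation. arXiv:2205.01736.
4. E. Hallman, D. Troester. A multilevel approach to stochastic trace estimation. arXiv:2103.10516.
5. F. Matti, H. He, D. Kressner, H. Y. Lam. Stochastic trace estimation for parameter-dependent matrices applied to spectral density approximation. arXiv, 2025.
6. V. Braverman, A. Krishnan, C. Musco. Sublinear time spectral density estimation. STOC 2022.
7. C. Musco, C. Musco, L. Rosenblatt, A. V. Singh. Sharper bounds for Chebyshev moment matching, with applications. COLT 2025.
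8. S. Jiang, H. Pham, D. Woodruff, Q. Zhang. Optimal sketching for trace estimation. NeurIPS 2021.
9. S. Chewi, J. de Dios Pont, J. Li, C. Lu, S. Narayanan. Query lower bounds for log-concave sampling. *J. ACM*, 2024.
10. S. J. Yu. Lower bounds for trace estimation via Block Krylov and other methods. arXiv:2506.22701.
11. M. Braverman, E. Hazan, M. Simchowitz, B. Woodworth. The gradient complexity of linear regression. COLT 2020.
12. M. Dereziński, E. Epperly, R. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842.
13. C. Musco, C. Musco, R. Shah, J. Urschel, N. West. Spectral density estimation for normal matrices. arXiv:2605.31430.
14. N. Korneichuk. *Exact Constants in Approximation Theory*. Cambridge, 1991.
15. A. F. Timan. *Theory of Approximation of Functions of a Real Variable*. Pergamon, 1963; N. I. Akhiezer. *Theory of Approximation*. Ungar, 1956.
16. P. Diaconis, S. Evans. Linear functionals of eigenvalues of random matrices. *Trans. AMS*, 2001.
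17. B. Simon. *Orthogonal Polynomials on the Unit Circle, Part 1*, Chapters 2 and 6. AMS, 2005.
18. D. Bump. *Lie Groups*, 2nd ed. Springer, 2013.
19. L. K. Hua. *Harmonic Analysis of Functions of Several Complex Variables in the Classical Domains*. AMS, 1963.
20. A. Tsybakov. *Introduction to Nonparametric Estimation*, Chapter 2. Springer, 2009.
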